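# Supersingular curves of genus at most eight exist in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every prime $p$ and every $g\le 8$ there is a smooth supersingular curve of genus $g$ in characteristic $p$. This was known for $g\le4$, and $g\le 8$ is the whole range in which a dimension count predicts such curves. For $p\ge5$ we show that every symmetric Newton polygon occurs in these genera. We also answer Ekedahl's question on superspecial curves of genus 4 for all $p\not\equiv13\pmod{24}$.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. Curves are smooth, projective and connected unless called stable. A curve is *superspecial* (resp. *supersingular*) if its Jacobian is isomorphic (resp. isogenous) to a product of supersingular elliptic curves.

Ekedahl [E] asked whether superspecial curves of genus 4 and 5 exist in every characteristic $p\ge 5$. Kudo and Harashita [KH] showed that there is none of genus 4 for $p=7$. This leaves the basic existence problem (see [P1]): is there a supersingular curve of genus $g$ in every characteristic, and which Newton polygons occur for curves?

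The supersingular locus in $\mathcal A_g$ has codimension
$$c=\lfloor (g+1)^2/4\rfloor .$$
For $g\geq 2$, this is at most $\dim\mathcal M_g=3g-3$ exactly when $g\le8$. The count alone proves nothing, because singular supersingular curves form families of excess dimension.

### Previous results

* For $g\le3$ every symmetric Newton polygon occurs (see [P1]). For $p=2$ there are supersingular curves of every genus [GV].
* Kudo, Harashita and Senda [KHS] constructed supersingular curves of genus 4 for every $p$. Pries [P2] proved that every symmetric Newton polygon of $p$-rank at least $g-4$ occurs.
* For $g=5,6,7,8$, supersingular curves were known only under congruence conditions on $p$ or for individual primes. Abelian covers of $\mathbb P^1$ with three branch points give sets of primes of density $\frac{25}{32},\frac{507}{512},\frac34,\frac{1023}{1024}$ respectively [BP1, S]. Further classes appear in [LMPT], and [BP2] treats $g=5$ with $p\equiv3\pmod4$. Computations cover $g=5,6$ for $13<p<10^5$ [Oh].
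* Superspecial curves of genus 4 were known for $p\equiv2\pmod3$ with $p$ odd [K], for the other classes given by quotients of Fermat curves in [E], and for $7<p<10^6$ [KHH, Oh].

### New results

**Theorem A.** *For every prime $p$ and every $g\le8$ there is a supersingular curve of genus $g$ over $\overline{\mathbb F}_p$.*

For a symmetric Newton polygon $\nu$ of height $2g$, let $W_\nu\subset\mathcal A_g$ be the closed Newton stratum and let $c(\nu)$ be its codimension.

**Theorem B.** *Let $g_0=8$ if $p\ge5$, and $g_0=7$ if $p=3$. Let $g\ge3$, and let $\nu$ be a symmetric Newton polygon of height $2g$ and $p$-rank at least $g-g_0$. Then the locus in $\mathcal M_g$ with Newton polygon $\nu$ is nonempty and has a component of codimension $c(\nu)$.*

In particular, every symmetric Newton polygon occurs when $g\le8$ and $p\ge5$. For $g=5,6,7,8$ the supersingular locus then has a component of dimension $3,3,2,1$ respectively.

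**Theorem C.** *If $p>7$ and $p\not\equiv13\pmod{24}$, there is a superspecial curve of genus 4 over $\overline{\mathbb F}_p$. It can be taken hyperelliptic if $p\equiv\pm1\pmod8$.*

We do not settle the class $p\equiv 13\pmod{24}$. Theorem C is proved in §6, independently of the other two.

### Method

Let $E$ be a supersingular elliptic curve. Each self-dual flag in the Hermitian space $\mathbb F_{p^2}^g$ gives a smooth branch of the supersingular locus through $E^g$ (§2). Smoothings of a chain of $g$ copies of $E$ move the Jacobian in tridiagonal directions to first order, and in pentadiagonal directions to second order. Comparing the two reduces the problem to linear algebra over $\mathbb F_{p^2}$ (§3), which we solve uniformly in $p$ (§4).

Smoothing curves of compact type is a standard approach to these questions [P1, P2]. The expansion in §3 is an algebraic form of the classical expansions of period matrices due to Poincaré and Fay. The construction in §4 is a semilinear version of the Darboux transformation of a Stieltjes string.

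We use two theorems of Oort.

**(O1)** [O2, Theorem 4.1] The stratum $W_\nu$ has pure codimension $c(\nu)=\#\{(x,y)\in\mathbb Z^2: 1\le x\le g,\ 0\le y<\nu(x)\}$.

**(O2)** [O1, Theorem 3.4] At a supersingular point of $\mathcal A_g$ with $a$-number 1, there are formal coordinates in which every $W_\nu$ is a linear subspace. The generic Newton polygon on that subspace is $\nu$.

From now on $p$ is odd, $K=\mathbb F_{p^2}$, and a bar denotes conjugation on $K$ and on $W(K)$. A matrix $T$ is *tridiagonal* (resp. *pentadiagonal*) if $T_{ab}=0$ for $|a-b|>1$ (resp. $|a-b|>2$).

## 2. Smooth branches of the supersingular locus

The covariant Dieudonné module of $E$ has a generator $e$ with $Fe=-Ve$. Then $\langle e,Fe\rangle\in\mathbb Z_p^\times$, and scaling $e$ by a unit of $W(K)$ makes this equal to 1. So the module $\mathbb D$ of $E^g$, with the product polarization, has a symplectic basis $e_a,f_a$ ($1\le a\le g$) with $Fe_a=f_a=-Ve_a$.

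We recall the universal equicharacteristic deformation of the polarized variety $E^g$, using the Serre–Tate theorem and displays ([O1, 1.12–1.15], [Z]). Let $x_i,y_i$ be any symplectic basis of $\mathbb D$ with $y_i\in V\mathbb D$. The deformation is defined over $k[[t_{ij}]]$, where $t_{ij}=t_{ji}$. It is obtained by composing the operators $F$ and $V^{-1}$ of the constant display with the automorphism
$$x_j\mapsto x_j,\qquad y_j\mapsto y_j+\sum_i[t_{ij}]x_i. \tag{1}$$
Here brackets denote Teichmüller lifts.

Write $T=(T_{ab})$ for the coordinates attached to the basis $e_a,f_a$, and put $\mathfrak D=\operatorname{Spec}k[[T]]$. Two properties follow from (1).

* A product of deformations of $E^I$ and $E^{I^c}$, for $I\subset\{1,\dots,g\}$, has block diagonal $T$. The blocks are the coordinates of the two factors.
* At a geometric point the $a$-number is $g-\operatorname{rank}T$, since $Fe_a=-Ve_a+\sum_b[T_{ab}]e_b$.

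For a basis $v_1,\dots,v_g$ of $K^g$, define a linear map on symmetric matrices by
$$\ell:\operatorname{Sym}_g(k)\to k^c,\qquad \ell(T)=(v_i^tTv_j)_{i\le j,\ i+j\le g+1}.$$
Its kernel depends only on the flag $V_i=\langle v_1,\dots,v_i\rangle$. Consider the condition

**(F1)** $v_i^t\bar v_j=0$ whenever $i+j\le g$.

**Proposition 1.** *Assume (F1). There is a $c$-tuple of power series $\Phi=\ell(T)+O(T^2)$ such that every fibre over the subscheme $\mathfrak B=\{\Phi=0\}\subset\mathfrak D$ is supersingular.*

Since $\ell$ is surjective, $\mathfrak B$ is regular and irreducible of codimension $c$.

*Proof.* Put $j'=g+1-j$. There is a basis $\tilde v_i$ of $W(K)^g$ with $\tilde v_i^t\bar{\tilde v}_{j'}=\delta_{ij}$ whose reduction spans the given flag. To construct it, lift $v_1$ to an isotropic vector by Hensel's lemma and complete it to a hyperbolic pair. Then continue in the orthogonal complement, whose reduction is $V_{g-1}/V_1$. In rank one, use that every unit of $\mathbb Z_p$ is a norm. Changing the basis within the flag changes $\ell$ by an automorphism of $k^c$, so we may assume that $\tilde v_i$ reduces to $v_i$.

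Let $x_i$ be the dual basis, defined by $x_i^t\tilde v_j=\delta_{ij}$. It also satisfies $x_i^t\bar x_{j'}=\delta_{ij}$. Regard $x_i$ as the element $\sum_a x_i(a)e_a$ of $\mathbb D$, and put $y_j=Fx_{j'}=-Vx_{j'}$. Then $x_i,y_i$ is a symplectic basis, so it gives a second coordinate system $t_{ij}$ on $\mathfrak D$.

Teichmüller lifting is linear on an ideal of square zero. Hence, modulo the square of the maximal ideal, the automorphism (1) depends only on the tensor $\sum t_{ij}\,x_i\otimes x_j$. Comparing with $\sum T_{ab}\,e_a\otimes e_b$ gives
$$t_{ij}=v_i^tTv_j+O(T^2).$$

Take $\Phi=(t_{ij})_{i\le j,\ i+j\le g+1}$. At a geometric point of $\mathfrak B$,
$$Fx_j=y_{j'}+\sum_{i>j}[t_{ij'}]x_i,\qquad Fy_{j'}=-px_j .$$
The submodules spanned by $\{x_i,y_{i'}:i\ge j\}$ form an $F$-stable filtration. On each graded piece $Fx=y$ and $Fy=-px$. So all slopes are $1/2$. ∎

## 3. Smoothing a chain of elliptic curves

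Let $C$ be a stable curve whose dual graph is a tree. Suppose that $g$ of its components, $E_1,\dots,E_g$, are identified with $E$, and that any others are rational. Then $\operatorname{Jac}C=E^g$.

The universal deformation ring $R_C$ is a power series ring over $k$ in $3g-3$ variables, and the Torelli map gives a homomorphism $k[[T]]\to R_C$. Each node $e$ has a parameter $s_e$, whose zero locus is the locus where the node persists. The $s_e$ are part of a regular system of parameters.

**Lemma 2.** *For $a\ne b$, the element $T_{ab}\in R_C$ is divisible by the product of the $s_e$ over the nodes between $E_a$ and $E_b$. If no other elliptic component lies between them, the quotient is a unit.*

*Proof.* Over $s_e=0$ the Jacobian is the product of the Jacobians of the two sides of $e$. So $s_e$ divides $T_{ab}$ when $e$ separates $E_a$ from $E_b$. This proves the first assertion.

In genus 2, the Torelli map $\mathcal M_2^{ct}\to\mathcal A_2$ on curves of compact type is well known to be an isomorphism of stacks. It identifies the boundary with the locus of products. Hence $T_{12}$ is a unit times the node parameter.

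In general, to test whether the quotient is a unit we may set $s_e=0$ for all nodes off the path from $E_a$ to $E_b$. The path then gives a family of genus 2 subcurves, whose Jacobian is a direct factor. Contracting its rational components gives a deformation of $E_a\cup E_b$. The node parameter of this deformation is, up to a unit, the product of the $s_e$ along the path. Now apply the genus 2 case. ∎

Let $g\ge3$ and $z=(z_2,\dots,z_{g-1})\in(E\setminus0)^{g-2}$, and put $z_1=0$. Let $C_z$ be the chain obtained by gluing $z_a\in E_a$ to $0\in E_{a+1}$ for $1\le a<g$.

By Lemma 2, the $T_{a,a+1}$ are node parameters. Where they all vanish, the $T_{aa}$ are the moduli of the components, and the remaining moduli are the positions of the points $z_a$. Thus
$$R:=R_{C_z}=k[[T_{aa},\,T_{a,a+1},\,u_2,\dots,u_{g-1}]].$$
Here $R/(T)=k[[u]]$ is the completed local ring of $(E\setminus 0)^{g-2}$ at $z$, and $u_a$ is a local coordinate at $z_a$.

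**Lemma 3.** *There is a nonconstant rational function $w$ on $E$, regular away from $0$, with the following property. For all $z$ and all $2\le a\le g-1$,*
$$T_{a-1,a+1}=T_{a-1,a}\,T_{a,a+1}\,w_a ,$$
*where $w_a\in R$ reduces modulo $(T)$ to the expansion $w(u_a)$ of $w$ at $z_a$. In particular $w:E\setminus0\to\mathbb A^1$ is surjective.*

*Proof.* First let $g=3$. The curves $C_z$ extend to a stable family over $E$, whose fibre at $z=0$ consists of three copies of $E$ attached to a projective line. This family has constant Jacobian $E^3$. It therefore defines a map from $E$ to the stack $\mathcal M_3^{ct}\times_{\mathcal A_3}\mathfrak D$, whose completed local rings at the image points are the rings $R_C$.

Consider the rational function $T_{13}/(T_{12}T_{23})$ on this stack. Regularity can be checked after completion, so by Lemma 2 it is regular at $C_z$ for $z\ne0$. Let $w$ be its pullback to $E\setminus0$.

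At $z=0$, Lemma 2 gives $T_{ab}=(\text{unit})\,s_as_b$, where $s_a$ belongs to the node on $E_a$. So the inverse function is a unit times $s_2^2$, which is regular and vanishes there. Hence $w$ has a pole at $0$.

For general $g$, set all node parameters other than $T_{a-1,a}$ and $T_{a,a+1}$ equal to zero. The Jacobian then has as a direct factor the Jacobian of a deformation of $E_{a-1}\cup E_a\cup E_{a+1}$. The assertion follows from the case $g=3$. ∎

Call a basis $v_1,\dots,v_g$ of $K^g$ a **good frame** if it satisfies (F1) and the following two conditions.

**(F2)** $\ker\ell$ contains a tridiagonal matrix $M$ with all $M_{a,a+1}\ne0$.

**(F3)** The restriction of $\ell$ to pentadiagonal symmetric matrices is surjective.

**Proposition 4.** *Suppose that $g\ge3$ and $K^g$ has a good frame. Then the supersingular locus of $\mathcal M_g$ has a component of codimension $c$ whose generic $a$-number is 1.*

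*Proof.* **Choice of the chain.** Write $\Phi=\ell(T)+q(T)+O(T^3)$ with $q$ quadratic. By (F3) there is a pentadiagonal symmetric $Y$ with $\ell(Y)=-q(M)$. By Lemma 3 we can choose $z$ with
$$M_{a-1,a}M_{a,a+1}\,w(z_a)=Y_{a-1,a+1}\qquad(2\le a\le g-1).$$

**Rescaling.** Let $\tau$ be a tridiagonal symmetric matrix of indeterminates, and put $R'=k[[\varepsilon,\tau,u]]$. Define $R\to R'$ by $u_a\mapsto u_a$ and
$$T_{ab}\mapsto\varepsilon M_{ab}+\varepsilon^2(Y_{ab}+\tau_{ab})\qquad(|a-b|\le1).\tag{2}$$
By Lemmas 2 and 3, the whole matrix $T$ satisfies
$$T\equiv\varepsilon M+\varepsilon^2(Y+Z)\pmod{\varepsilon^3}.$$
Here $Z$ is the pentadiagonal symmetric matrix with $Z_{ab}=\tau_{ab}$ for $|a-b|\le1$ and
$$Z_{a-1,a+1}=M_{a-1,a}M_{a,a+1}\bigl(w(u_a)-w(z_a)\bigr).$$
Since $w$ is nonconstant, the $3g-3$ entries $Z_{ab}$ with $0\le b-a\le2$ form a system of parameters of $k[[\tau,u]]$.

Since $\ell(M)=0$ and $\ell(Y)+q(M)=0$, in $R'$ we have
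$$\Phi=\varepsilon^2\Psi,\qquad\Psi\equiv\ell(Z)\pmod\varepsilon .$$
By (F3), the components of $\ell(Z)$ are $c$ independent linear forms in that system of parameters. So $\varepsilon$ and the components of $\Psi$ are part of a system of parameters of $R'$. Let $\mathfrak q$ be a minimal prime over $(\Psi)$. Then $\mathfrak q$ has height $c$ and does not contain $\varepsilon$.

**The curve.** Let $\mathfrak p\subset R$ be the inverse image of $\mathfrak q$. Each node parameter $T_{a,a+1}$ maps to $\varepsilon$ times a unit, so the curve over $\mathfrak p$ is smooth. It is supersingular by Proposition 1.

The minor of $T$ obtained by deleting the first column and the last row maps to $\varepsilon^{g-1}\bigl(\prod_aM_{a,a+1}+O(\varepsilon)\bigr)$. This is not in $\mathfrak q$, so the $a$-number is 1.

**The codimension.** The ring $R'$ is a completion of the quotient of $R[\varepsilon,\tau]$ by the relations (2). After inverting $\varepsilon$, that quotient becomes $R[\varepsilon^{\pm1}]$. Hence $R'_{\mathfrak q}$ is flat over $R$. As $\mathfrak q$ is minimal over $\Phi R'$, it follows that $\mathfrak p$ is minimal over $\Phi R$ and has height $c$.

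By (O2), the supersingular locus of $\mathcal A_g$ is smooth of codimension $c$ where the $a$-number is 1. Its pullback along the regular morphism $\mathfrak D\to\mathcal A_g$ is therefore regular of codimension $c$ at the image of $\mathfrak p$. It contains $\mathfrak B$, so it coincides with $\mathfrak B$ near that point.

Thus $\mathfrak p$ is a generic point of the supersingular locus of $\operatorname{Spec}R$. Since $\operatorname{Spec}R\to\overline{\mathcal M}_g$ is flat, the image of $\mathfrak p$ is the generic point of the required component. ∎

## 4. Construction of good frames

In this section, products and quotients of vectors are taken componentwise. We write $\Delta v(a)=v(a+1)-v(a)$.

### 4.1. Strings

A *string* of length $n$ is a pair $(m,r)\in(K^\times)^n\times(K^\times)^{n-1}$. Its matrix $M$ is defined by
$$(Mv)(a)=\frac{\Delta v(a)}{r_a}-\frac{\Delta v(a-1)}{r_{a-1}},$$
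where undefined terms are omitted. This matrix is symmetric and tridiagonal, with $M_{a,a+1}=1/r_a$, and it kills constant vectors.

The string is *nilpotent* if there are vectors $v_1=(1,\dots,1),v_2,\dots,v_n$ in $K^n$ with
$$Mv_{j+1}=m\bar v_j\qquad(1\le j<n).$$
The semilinear map $v\mapsto\overline{Mv/m}$ sends $v_n\mapsto\dots\mapsto v_1\mapsto0$. So the $v_j$ form a basis, which we call a *Jordan basis*. Multiplying $m$ or $r$ by an element of $K^\times$ only rescales the $v_j$, and we do this freely. The string is *real* if $m\in\mathbb F_p^n$.

**Lemma 5.** *For a real nilpotent string, put $h(v,v')=\sum_am_av(a)\overline{v'(a)}$. Then $h(v_i,v_j)=0$ for $i+j\le n$, and $v_i^tMv_j=0$ for $i+j\le n+1$.*

*Proof.* For $j<n$ we have $h(v_i,v_j)=v_i^tMv_{j+1}$. By symmetry of $M$, this is $0$ if $i=1$, and it is $\overline{h(v_{i-1},v_{j+1})}$ if $i>1$. Both claims follow by induction on $i$. ∎

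Write $m_a=d_a\bar d_a$ and rescale the $a$-th coordinate by $d_a$. This makes $h$ the standard Hermitian form and preserves the spaces of tridiagonal and pentadiagonal matrices. Hence **a real nilpotent string of length $g$ gives a basis satisfying (F1) and (F2)**. Condition (F3) may be checked before rescaling.

**Lemma 6 (extension).** *Let $(m',r')$ be a nilpotent string of length $n-1$, with Jordan basis $v'_j$. Let $\xi\in(K^\times)^{n-1}$ satisfy $\xi_a-\xi_{a+1}=r'_a$. Put $S_a=1/\xi_a$ and $S_0=S_n=0$, and define*
$$m_a=S_a-S_{a-1},\qquad r=\overline{m'}\,\xi\bar\xi,\qquad\delta=\overline{m'}\,\bar\xi .$$
*Then $(m,r)$ is a nilpotent string of length $n$. It has a Jordan basis with $\Delta v_{j+1}=\delta v'_j$ for $1\le j<n$.*

*Proof.* For $1<a<n$ we have $m_a=S_aS_{a-1}r'_{a-1}$. Also $m_1=S_1$ and $m_n=-S_{n-1}$. So all $m_a$ are nonzero. For $j<n$, define $v_j$ by
$$m_a\overline{v_j(a)}=S_av'_j(a)-S_{a-1}v'_j(a-1).\tag{3}$$
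Then $v_1=(1,\dots,1)$. For $1\le a<n$, omitting undefined terms, (3) gives
$$\overline{v_j(a)}=v_j'(a)+\xi_a\frac{\Delta v_j'(a-1)}{r'_{a-1}},\qquad
\overline{v_j(a+1)}=v_j'(a)+\xi_a\frac{\Delta v_j'(a)}{r'_a}.$$
Subtracting gives $\Delta\bar v_j=\xi\cdot M'v'_j$, where $M'$ is the matrix of $(m',r')$. Hence $\Delta v_j=\delta v'_{j-1}$ for $2\le j<n$.

Choose $v_n$ with $\Delta v_n=\delta v'_{n-1}$. Then $\Delta v_{j+1}/r=Sv'_j$ for all $j<n$, and (3) says that $Mv_{j+1}=m\bar v_j$. ∎

**Lemma 7.** *Suppose a string of length $g$ is obtained by two extensions from a nilpotent string of length $g-2$ with Jordan basis $\eta_j$. Then its Jordan basis satisfies (F3), provided that*
$$\text{the vectors }\eta_i\eta_j\quad(i\le j,\ i+j\le g-3)\text{ are linearly independent.}\tag{4}$$

*Proof.* Let $D=\delta^{-1}\Delta$ be the operator for the last extension, and let $D'$ be the one for the preceding extension. Up to nonzero scalars:

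* $D$ kills $v_1$ and sends $v_{j+1}$ to $v'_j$;
* $D'D$ kills $v_1,v_2$ and sends $v_{j+2}$ to $\eta_j$.

We use three families of pentadiagonal matrices.

1. For $T=\operatorname{diag}(d)$, we have $v_1^tTv_j=\sum_a d_av_j(a)$. These values can be prescribed arbitrarily.
2. For $T=D^t\operatorname{diag}(d)D$, we have $Tv_1=0$ and $v_2^tTv_j=\sum_a d_av'_{j-1}(a)$ for $j\ge2$. These values can be prescribed arbitrarily.
3. For $T=(D'D)^t\operatorname{diag}(d)(D'D)$, we have $Tv_1=Tv_2=0$, and $v_{i+2}^tTv_{j+2}$ is a nonzero multiple of $\sum_a d_a\eta_i(a)\eta_j(a)$. By (4), the values occurring in $\ell$ can be prescribed arbitrarily.

Using the three families in this order, we reach any value of $\ell$. ∎

Condition (4) depends only on the flag of the $\eta_j$. It holds automatically for $g\le6$, since then it involves at most $\eta_1^2=\eta_1$ and $\eta_1\eta_2=\eta_2$.

### 4.2. Explicit strings

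**Proposition 8.** *Good frames exist for $3\le g\le7$ if $p$ is odd, and for $g=8$ if $p\ge5$.*

*Proof.* We apply Lemma 6 repeatedly, recording $m$ and $r$ up to scalars. At each step $\xi$ must have nonzero entries, and $\Delta\xi$ must be a nonzero multiple of the preceding $r$. If $\xi$ has entries in $\mathbb F_p$, the new string is real. Entries that are not needed are left blank.

Start from the string $m=(1)$ of length 1.

| $n$ | $\xi$ | $m$ | $r$ |
|---|---|---|---|
| 2 | $(1)$ | $(1,-1)$ | $(1)$ |
| 3 | $(1,-1)$ | $(1,-2,1)$ | $(1,-1)$ |

This settles $g=3$. We continue from this string in two ways.

**Odd genus.** Choose $b\in K\setminus\mathbb F_p$ with $b\bar b=2$. This is possible because $p+1\ge4$ elements have norm 2, and at most two of them lie in $\mathbb F_p$.

| $n$ | $\xi$ | $m$ | $r$ |
|---|---|---|---|
| 4 | $(1,b/2,1)$ | $(1,\bar b-1,1-\bar b,-1)$ | $(1,-1,1)$ |
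| 5 | $(1,-1,1,-1)$ | $(1,-2,2,-2,1)$ | $(1,b-1,1-b,-1)$ |
| 6 | $(2-b,1-b,2-2b,1-b,2-b)$ | | $(1,-1,4,-1,1)$ |
| 7 | $(2,1,2,-2,-1,-2)$ | real | |

Row 6 uses the identity $(2-b)(2-\bar b)=2(1-b)(1-\bar b)$. The strings of length 5 and 7 are real. This settles $g=5$.

For $g=7$, we must show that $\eta_1,\eta_2,\eta_3,\eta_2^2$ are independent for the string of length 5. In row 5 we have $\delta=(1,1-b,1-b,1)$, so we may take
$$\eta_2=(b-2,\ b-1,\ 0,\ 1-b,\ 2-b).$$
By Lemma 5, the linear form $h(\cdot,\eta_1)$ kills $\eta_1,\eta_2,\eta_3$. On the other hand,
$$h(\eta_2^2,\eta_1)=2(b-2)^2-4(b-1)^2=2b(\bar b-b)\ne0 .$$
This settles $g=7$.

**Even genus.** Choose $\theta\in K^\times$ with $\bar\theta=-\theta$, and put $\kappa=\theta^2-1\in\mathbb F_p^\times$.

| $n$ | $\xi$ | $m$ | $r$ |
|---|---|---|---|
| 4 | $(1,-1,1)$ | $(1,-2,2,-1)$ | $(1,-2,1)$ |
| 5 | $(\theta,\theta-1,\theta+1,\theta)$ | $(\kappa,\theta+1,-2\theta,\theta-1,-\kappa)$ | $(-\theta^2,2\kappa,-2\kappa,\theta^2)$ |
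| 6 | $(-1,\kappa,-\kappa,\kappa,-1)$ | $(-\kappa,\theta^2,-2,2,-\theta^2,\kappa)$ | $(-1,(\theta-1)\kappa,-2\theta\kappa,(\theta+1)\kappa,1)$ |
| 7 | $(\theta^2,\kappa,\theta\kappa,-\theta\kappa,\kappa,\theta^2)$ | | $(\rho_1,\rho_2,\rho_3,-\rho_3,-\rho_2,-\rho_1)$ |

The strings of length 4 and 6 are real. This settles $g=4$ and $g=6$.

In row 7, the vector $r$ has the displayed form with $\rho_i\in\mathbb F_p^\times$. Indeed, the preceding $m$ has entries in $\mathbb F_p$ and changes sign under reversal, while $\xi\bar\xi$ is unchanged by reversal.

The next vector $\xi$ is therefore palindromic, and its entries are
$$t,\quad t-\rho_1,\quad t-\rho_1-\rho_2,\quad t-\rho_1-\rho_2-\rho_3$$
for a free parameter $t$. If $p\ge5$, some $t\in\mathbb F_p$ makes all four nonzero. This gives a real nilpotent string of length 8.

It remains to show that $\eta_1,\eta_2,\eta_3,\eta_4,\eta_2^2,\eta_2\eta_3$ are independent for the string of length 6. Up to scalars, the vectors $\delta$ in rows 5 and 6 are
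$$\delta^{(5)}=(-\theta,\ 2+2\theta,\ 2-2\theta,\ \theta),\qquad\delta^{(6)}=(1,\ \theta-1,\ 2\theta,\ \theta+1,\ -1).$$
We have $\delta^{(5)}=\Delta\zeta$ for $\zeta=(-2,-2-\theta,\theta,2-\theta,2)$. By Lemma 6, without changing the flag, we may take any solutions of $\Delta\eta_2=\delta^{(6)}$ and $\Delta\eta_3=\delta^{(6)}\zeta$. We take
$$\eta_2=(-2\theta,\ 1-2\theta,\ -\theta,\ \theta,\ 1+2\theta,\ 2\theta),\qquad
\eta_3=(0,\ -2,\ -\theta-\theta^2,\ \theta^2-\theta,\ 2,\ 0).$$

By Lemma 5, the linear forms $h(\cdot,\eta_1)$ and $h(\cdot,\eta_2)$ kill $\eta_1,\dots,\eta_4$. With $m$ as in row 6,
$$\begin{pmatrix}h(\eta_2^2,\eta_1)&h(\eta_2\eta_3,\eta_1)\\ h(\eta_2^2,\eta_2)&h(\eta_2\eta_3,\eta_2)\end{pmatrix}
=\begin{pmatrix}-8\theta^3&-8\theta^2\\ 8\theta^3&12\theta^4-4\theta^2\end{pmatrix}.$$
The determinant is $-96\,\theta^5\kappa$, which is nonzero for $p\ge5$. This settles $g=8$. ∎

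## 5. Proofs of Theorems A and B

**Proof of Theorem A.** The cases $g\le2$ are classical, and the case $p=2$ is [GV]. Propositions 4 and 8 cover all other cases except $(g,p)=(8,3)$, since a nonempty closed locus in $\mathcal M_g$ has a $k$-point.

For $(g,p)=(8,3)$, take $y^2=x^{17}+1$. Since $34$ divides $3^8+1$, this curve is a quotient of the Hermitian curve of degree $3^8+1$. Hence it is supersingular. ∎

**Proof of Theorem B.** First let $3\le g\le g_0$. Choose a closed point $x$ of the component in Proposition 4 that has $a$-number 1 and lies on no other component of the supersingular locus. Work in the completed local ring of $\mathcal M_g$ at $x$, and let $Z$ be an irreducible component of the preimage of $W_\nu$.

By (O2), $W_\nu$ is defined locally by $c(\nu)$ equations, so $\operatorname{codim}Z\le c(\nu)$. The supersingular locus in $Z$ is defined by $c-c(\nu)$ further equations, and it has codimension at least $c$ in the whole space. Hence $\operatorname{codim}Z=c(\nu)$.

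This holds for every $\nu$. Suppose the generic Newton polygon on $Z$ were some $\nu'\neq\nu$. Then $Z$ would be a component of the preimage of $W_{\nu'}$, so it would have codimension $c(\nu')>c(\nu)$. This is a contradiction, so the generic polygon is $\nu$.

For $g>g_0$ we use induction on $g$, following Pries [P1]. The polygon $\nu$ is obtained by adding the slopes $0$ and $1$ to a polygon $\nu_0$ of height $2g-2$. The polygon $\nu_0$ satisfies the hypothesis, and $c(\nu)=c(\nu_0)$ by (O1).

Take a general curve in a component of codimension $c(\nu_0)$ of the $\nu_0$-locus in $\mathcal M_{g-1}$, and attach an ordinary elliptic curve. Near the resulting point of $\mathcal M_g^{ct}$, the intersection of the $\nu$-locus with the boundary divisor has codimension $c(\nu)+1$ in $\mathcal M_g^{ct}$.

Since $\mathcal A_g$ is smooth, (O1) shows that every component of the $\nu$-locus in $\mathcal M_g^{ct}$ has codimension at most $c(\nu)$. So a component through our point is not contained in the boundary, and it has codimension exactly $c(\nu)$. ∎

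## 6. Proof of Theorem C

A curve is superspecial exactly when its Cartier operator vanishes. For odd $p\equiv2\pmod3$, the genus 4 curve $x^3+y^3+w^3=2yw+z^2=0$ is superspecial [K]. It remains to treat $p\equiv19\pmod{24}$ and $p\equiv\pm1\pmod8$.

### 6.1. The case $p\equiv19\pmod{24}$

Let $X$ be the curve $y^{24}=x(1-x)^5$. It is a cyclic cover of $\mathbb P^1$ with local monodromies $(1,5,18)$, and it has genus 9.

By the Chevalley–Weil formula, the characters of $\mu_{24}$ on $H^0(X,\Omega^1)$ form a set $\Sigma\subset\mathbb Z/24$ with $\Sigma\cap-\Sigma=\emptyset$. Multiplication by 5 permutes $(1,5,18)$, so $5\Sigma=\Sigma$. Since $p\equiv-5\pmod{24}$, we get $p\Sigma=-\Sigma$. The Cartier operator maps the eigenspace of $pj$ to that of $j$. Hence it vanishes on $H^0(X,\Omega^1)$.

The curve $X$ has the involution
$$\iota(x,y)=\bigl(1-x,\ y^5/(1-x)\bigr).$$
Its fixed points lie over $x=1/2$ or $x=\infty$. Over $x=1/2$ they are the four points with $y^4=1/2$. At the six points over $\infty$, the function $y^4/x$ takes the six values $\omega$ with $\omega^6=-1$. The involution sends $\omega$ to $\omega^{-1}$, so it fixes none of these.

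By Riemann–Hurwitz, $X/\iota$ has genus 4. Its Cartier operator is a restriction of that of $X$, so it is superspecial.

### 6.2. The case $p\equiv\pm1\pmod8$, $p>7$

Consider the genus 4 curves
$$H_\lambda:\ y^2=f(x)=x(x^4-1)(x^4+2\lambda x^2+1),\qquad\lambda\ne\pm1 .$$
Taniguchi, Ohashi and Takagi [TOT] studied this family by computer, and their data suggested the congruence condition.

Put $n=(p-1)/2$ and write $f^n=\sum c_sx^s$. The Cartier–Manin matrix is $N=(c_{ip-j})_{1\le i,j\le4}$.

**Step 1: each $H_\lambda$ is ordinary or superspecial.** The automorphisms $(x,y)\mapsto(-x,\sqrt{-1}\,y)$ and $(x,y)\mapsto(1/x,\sqrt{-1}\,y/x^5)$ generate a quaternion group whose centre acts by $-1$ on $H^1_{dR}$. So $H^1_{dR}=U\otimes\mathcal W$, where $U$ is the two-dimensional symplectic representation and $\mathcal W$ is an orthogonal bundle of rank 4.

The Hodge and conjugate filtrations are $U\otimes L$ and $U\otimes L'$, for maximal isotropic subbundles $L,L'\subset\mathcal W$. The $a$-number is $2\dim(L\cap L')$. The parity of $\dim(L\cap L')$ records whether $L$ and $L'$ lie in the same ruling of the quadric. It is therefore independent of $\lambda$.

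For $\lambda=0$ we have $f=x(x^8-1)$, and $c_{ip-j}\ne0$ exactly when $(2i-1)p\equiv2j-1\pmod{16}$. So $N$ is invertible for $p\equiv1,7\pmod{16}$ and zero for $p\equiv9,15\pmod{16}$. In both cases the parity is even. Hence every $H_\lambda$ has $a$-number 0 or 4.

**Step 2: $\det N$ has a root other than $\pm1$.** Let $\gamma_s(\lambda)$ be the coefficient of $X^s$ in $(X^2-1)^n(X^2+2\lambda X+1)^n$, and put $e=\lfloor n/2\rfloor$. We have $c_{n+2s}=\gamma_s$, the other coefficients vanish, and $c_{10n-s}=(-1)^nc_s$. So $N$ splits into two $2\times2$ blocks with the same determinant up to sign, and
$$\det N=\pm\bigl(\gamma_e\gamma_{e+2n}-\gamma_{e-1}\gamma_{e+2n+1}\bigr)^2 .$$

We have $\deg\gamma_s\le\min(s,n)$ and $\deg\gamma_e=e$. The congruence on $p$ makes $n+e$ even. Hence the coefficient of $\lambda^n$ in $\gamma_{e+2n}$ is $\pm2^n\binom{n}{(n+e)/2}\ne0$. Therefore $\det N$ has degree $2(n+e)$ in $\lambda$.

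The determinant of the Cartier–Manin matrix is an $\mathrm{SL}_2$-invariant of degree $4n$ of binary forms of degree 10. The binary octahedral group preserves $xz(x^4-z^4)$ up to sign, and it preserves the pencil spanned by $x^4+z^4$ and $x^2z^2$. It permutes transitively the three members $(x^2\pm z^2)^2$ and $x^2z^2$, which correspond to $\lambda=\pm1,\infty$.

So $\det N$, as a form of degree $4n$ on this pencil, vanishes to the same order at these three points. At $\infty$ the order is $4n-2(n+e)=2(n-e)$. The number of other zeros, counted with multiplicity, is
$$4n-6(n-e)=6e-2n\ \ge\ n-3\ >\ 0 .$$
At such a zero, $H_\lambda$ is smooth and not ordinary. By Step 1 it is superspecial. ∎
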